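\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Ent}{\operatorname{Ent}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Nodal domains on random regular graphs]{Nodal domain count and level set percolation on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elon and Smilansky conjectured that the level sets of an eigenfunction of a large random $d$-regular graph undergo the percolation transition of the Gaussian wave on the $d$-regular tree. We prove this for every fixed $d\ge3$, simultaneously for all nontrivial eigenfunctions. A level set has at most one giant component, and its density is the percolation probability of the wave. We also determine the number of nodal domains of every eigenfunction to leading order. It is linear in the number of nodes whenever the eigenvalue stays below and away from $2\sqrt{d-1}$. For $d\ge8$, every nontrivial eigenfunction has exactly two giant nodal domains. Along the way we show that the Gaussian limit found by Backhausz and Szegedy has variance one throughout the spectrum. The proofs remove edges while preserving an eigenpair, and then count the ways in which the loose ends can be rejoined.
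\end{abstract}

\maketitle

\section{Introduction}
Since the theorems of Sturm and Courant, the sign pattern of an eigenfunction has been compared with the position of its eigenvalue in the spectrum. On a tree the comparison is exact: a generic $k$-th eigenfunction has $k$ nodal domains. On a graph with $\beta$ independent loops, the number $\nu(f_k)$ of its nodal domains only satisfies
\[
k-\beta\le\nu(f_k)\le k .
\]
The lower bound is due to Berkolaiko \cite{Ber}. Deidda, Putti and Tudisco \cite{DPT} refined it and extended it to the $p$-Laplacian. A connected $d$-regular graph with $N$ nodes has $\beta=(d-2)N/2+1$, so these inequalities leave even the order of magnitude of $\nu(f_k)$ undecided for much of the spectrum.

For random regular graphs there is a precise prediction. Following experiments of Dekel, Lee and Linial \cite{DLL}, Elon \cite{El1} conjectured that the eigenfunctions look locally like a Gaussian process on the regular tree, the \emph{Gaussian wave}, and that this process governs the nodal count. He then showed that the level sets of the wave have a percolation threshold \cite{El2}. Elon and Smilansky \cite{ES} conjectured, with numerical support, that a giant component appears in the level sets of eigenfunctions at the same threshold.

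Several parts of this picture have been established. Backhausz and Szegedy \cite{BS} proved that local limits of approximate eigenfunctions are Gaussian waves of some variance $\sigma^2\in[0,1]$; see \cite{DM} for an extension to other trees. Their theorem allows $\sigma=0$, in which case it says nothing about signs. Huang and Yau \cite{HY} proved that all eigenfunctions are delocalized, and He, Huang and Yau \cite{HHY} obtained $\sigma=1$ at the edge of the spectrum. Ganguly, McKenzie, Mohanty and Srivastava \cite{GMMS} proved that every eigenfunction with adjacency eigenvalue below $-2\sqrt{d-2}-\varepsilon$ has at least $N/(\log N)^{C}$ nodal domains. Giant components of level sets have been obtained for the Gaussian free field \cite{Ce,CK}, which is a random function on a given graph. An eigenfunction has no randomness of its own, and we know of no corresponding result for it.

Our aim is to prove the percolation conjecture and the predicted nodal count. One step of our argument resembles the method of \cite{DPT}, which builds on \cite{Ber}. There, edges are removed in a way that preserves an eigenpair until a forest is left, and information is recovered by putting the edges back. We use the fact that they need not be put back in their original places. Any two loose ends that carry matching values can be joined, and the eigenpair survives. Counting these reconstructions gives the entropy functional of \cite{Bow,BS}. We show that every eigenfunction, after a small perturbation, maximizes this functional up to an error $N^{-c}$.

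This has two consequences. First, the polynomial error is much smaller than the polylogarithmic losses in \cite{HY}. It forces all moments to be Gaussian, and in particular $\sigma=1$. Second, an event that is exponentially unlikely under random rejoining cannot occur for any eigenfunction. This supplies the missing randomness and yields the giant component, which local convergence alone cannot detect.

Section \ref{sec:not} fixes the notation and Section \ref{sec:main} states the results. Section \ref{sec:prel} collects preliminary facts. Section \ref{sec:pert} develops the removal and rejoining of edges. Section \ref{sec:local} identifies the local limit, and Section \ref{sec:nodal} treats nodal domains and level sets. A lemma of linear algebra is proved in the appendix.

\section{Notation}\label{sec:not}
Fix $d\ge3$ and put
\[
q=d-1,\qquad \lambda_*=2\sqrt q,\qquad I=[-\lambda_*,\lambda_*].
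\]
Let $\Gc=(V,E)$ be a uniformly random simple $d$-regular graph on $N$ nodes, with $dN$ even, and let $A$ be its adjacency matrix. We write \emph{whp} for ``with probability tending to one as $N\to\infty$''. The constants $c,C>0$ depend only on $d$ unless stated otherwise, and $N$ is always large.

By an \emph{eigenfunction} we mean a real eigenvector $f$ of $A$ with $\sum_vf(v)=0$ and $\sum_vf(v)^2=N$. We denote by $\lambda(f)$ the point of $I$ closest to its eigenvalue.

\begin{definition}
The \emph{clusters} of a function $f$ at level $\alpha$ are the connected components of the subgraph induced by $\{f>\alpha\}$. Their sizes are $L_1(f,\alpha)\ge L_2(f,\alpha)\ge\dots$, with missing sizes equal to zero. The \emph{nodal domains} of $f$ are the clusters of $f$ and of $-f$ at level $0$. Their number is $\nu(f)$.
\end{definition}

We generate $\Gc$ from a uniform pairing $\pi$ of the half-edges $(v,i)$, where $v\in V$ and $1\le i\le d$. The resulting graph is simple with probability bounded away from zero, and it is then uniform \cite{Wor}. Hence whatever holds whp for $\pi$ holds whp for $\Gc$.

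Let $\Tc$ be the $d$-regular tree with root $o$. A random covering map $\Tc\to\Gc$ sends $o$ to a uniform node and is extended outwards by independent uniform bijections between the remaining neighbours. Composing $f$ with it gives the \emph{lift} $\tilde f$, a random function on $\Tc$ whose law is invariant under all automorphisms. Functions on graphs \emph{converge locally} if their lifts converge in law in the product topology.

The \emph{star} of a function at a node is the vector $(x_0,x_1,\dots,x_d)$ of its values at that node and at its neighbours. We write $H$ for Shannon entropy and $\Ent$ for differential entropy. The relative entropy of a random vector $Y$ with respect to the standard Gaussian is $D(Y)$.

\section{Gaussian waves and main results}\label{sec:main}

\subsection{Gaussian waves}
For $\lambda\in I$, the radial solution of the eigenvalue equation on $\Tc$ is given by
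\begin{equation}\label{eq:radial}
\phi_0=1,\qquad \phi_1=\lambda/d,\qquad \lambda\phi_r=\phi_{r-1}+q\phi_{r+1}.
\end{equation}

\begin{definition}[\cite{El2}]
The \emph{Gaussian wave} $\Psi_\lambda$ is the centred Gaussian process on $\Tc$ with $\E\,\Psi_\lambda(u)\Psi_\lambda(v)=\phi_{\operatorname{dist}(u,v)}$.
\end{definition}

Almost surely, $\Psi_\lambda$ satisfies the eigenvalue equation at every node. Let $\mathcal N_o$ be its nodal domain containing $o$, and define
\[
\nu_d(\lambda)=\E\,\frac1{|\mathcal N_o|},\qquad
\theta_d(\lambda,\alpha)=\Pb\big(o\text{ lies in an infinite cluster of }\Psi_\lambda\text{ at level }\alpha\big).
\]

\subsection{Main results}
In the following statements the suprema run over all eigenfunctions of $\Gc$. The first theorem identifies the local limit.

\begin{theorem}\label{thm:wave}
For every bounded continuous function $F$ of finitely many coordinates,
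\[
\sup_f\big|\E F(\tilde f)-\E F(\Psi_{\lambda(f)})\big|\to0\quad\text{in probability},
\]
where the first expectation is over the covering map only. Moreover, for each $k$ there is $c_k>0$ such that, whp, every eigenfunction satisfies
\[
\Big|\frac1N\sum_vf(v)^k-\E Z^k\Big|\le N^{-c_k},
\]
where $Z$ is a standard normal variable.
\end{theorem}

The second theorem gives the nodal count.

\begin{theorem}\label{thm:count}
The function $\nu_d$ is continuous on $I$, positive on $[-\lambda_*,\lambda_*)$, and zero at $\lambda_*$. Moreover,
\[
\sup_f\Big|\frac{\nu(f)}N-\nu_d(\lambda(f))\Big|\to0\quad\text{in probability}.
\]
\end{theorem}

The third theorem proves the conjecture of Elon and Smilansky.

\begin{theorem}\label{thm:giant}
The function $\theta_d$ is continuous on $I\times\R$. For every $\alpha_0>0$,
\[
\sup_f\sup_{|\alpha|\le\alpha_0}\bigg(\Big|\frac{L_1(f,\alpha)}N-\theta_d(\lambda(f),\alpha)\Big|+\frac{L_2(f,\alpha)}N\bigg)\to0\quad\text{in probability}.
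\]
\end{theorem}

\begin{corollary}\label{cor:two}
There is $c>0$ such that, whp, every eigenfunction with $\lambda(f)\ge-d\cos(2\pi/d)$ has one positive and one negative nodal domain with at least $cN$ nodes, while each of its other nodal domains has $o(N)$ nodes. For $d\ge8$ this covers all eigenfunctions. For every $d\ge3$, an eigenfunction of the second largest eigenvalue has two nodal domains with $N/2+o(N)$ nodes each.
\end{corollary}

We compare these statements with the earlier ones. Theorem \ref{thm:wave} replaces $\sigma\in[0,1]$ in \cite{BS} by $\sigma=1$. Unlike \cite{HHY}, it covers the whole spectrum at once. Theorem \ref{thm:count} removes the logarithmic loss of \cite{GMMS}, gives the constant, and extends the range of eigenvalues to the largest possible one. Theorem \ref{thm:giant} shows that there is a unique giant cluster below the threshold of the wave. By the continuity of $\theta_d$, there is none at or above it. We obtain no rate of convergence in Theorems \ref{thm:count} and \ref{thm:giant}.

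\section{Preliminary properties of random regular graphs and Gaussian waves}\label{sec:prel}

\subsection{Good pairings}
Let $\mu$ be the Kesten--McKay law, that is, the spectral measure of $\Tc$ at $o$. It has support $I$ and a bounded density. We use the following results of Huang and Yau. The first two items follow from their eigenvalue rigidity theorem, and the third is their delocalization theorem.

\begin{theorem}[\cite{HY}]
There are $c_0>0$ and $C_0\ge1$ such that, whp:
\begin{enumerate}
\item[(H1)] all eigenvalues of $A$ except the largest one lie within $N^{-c_0}$ of $I$;
\item[(H2)] the empirical spectral measure of $A$ is within $N^{-c_0}$ of $\mu$ in the $1$-Wasserstein distance;
\item[(H3)] every eigenfunction satisfies $\|f\|_\infty\le M:=(\log N)^{C_0}$.
\end{enumerate}
\end{theorem}

A pairing is \emph{good} if its graph is simple, satisfies (H1)--(H3), and has at most $\sqrt N$ cycles of length at most $\log\log N$. The last condition holds whp by a first moment bound.

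\subsection{The wave on a star}\label{sec:star}
Fix $\lambda\in I$. Let $K$ be the covariance matrix of a star $(x_0,\dots,x_d)$ of $\Psi_\lambda$, and let $K_e$ be that of $(x_0,x_1)$. Given $x_0$, the other coordinates have variance $\varsigma^2=1-\lambda^2/d^2$ and pairwise correlation $-1/q$. So the kernel of $K$ is spanned by $\mathbf n=(-\lambda,1,\dots,1)$. On $\Wc=\mathbf n^\perp$ the matrix $K$ is invertible, uniformly in $\lambda$. In particular, $(x_0,x_1,x_2)$ has a positive density on $\R^3$. Let $K'$ be the covariance matrix of $(x_0,\dots,x_{d-1})$.

\begin{lemma}\label{lem:det}
The potential $U(\lambda)=\int\log|\lambda-x|\,d\mu(x)$ satisfies
\[
-U(\lambda)=\tfrac12\log\det K'-\tfrac d4\log\det K_e .
\]
\end{lemma}
\begin{proof}
For $\operatorname{Im}z>0$, let $m$ be the root of $z=qm+1/m$ that vanishes at infinity. Then $\int(z-x)^{-1}d\mu=(z-dm)^{-1}=m/(1-m^2)$. Comparing derivatives and the behaviour at infinity gives
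\[
\int\log(z-x)\,d\mu(x)=-\log m-\tfrac{d-2}2\log(1-m^2).
\]
As $z\to\lambda$ we have $|m|^2\to1/q$ and $|1-m^2|^2\to(d^2-\lambda^2)/q^2$. Hence
\[
U(\lambda)=\tfrac q2\log q-\tfrac{d-2}4\log(d^2-\lambda^2).
\]
The claim follows from $\det K_e=\varsigma^2$ and $\det K'=\varsigma^{2q}d^{d-2}q^{-q}$.
\end{proof}

Let $\mathbf p_0,\dots,\mathbf p_d\in\Wc$ be the columns of $K^{1/2}$, and write $\lambda/d=\sin2\varphi$ with $|\varphi|<\pi/4$. Put $J_ix=(x_0,x_i)$. The rows $\mathbf a_i,\mathbf b_i$ of
\[
\bar B_i=K_e^{-1/2}J_iK^{1/2}
\]
form an orthonormal basis of the plane $E_i=\operatorname{span}(\mathbf p_0,\mathbf p_i)$, and
\[
\mathbf p_0=\cos\varphi\,\mathbf a_i+\sin\varphi\,\mathbf b_i,\qquad
\mathbf p_i=\sin\varphi\,\mathbf a_i+\cos\varphi\,\mathbf b_i .
\]
The unit vectors $\mathbf z_i=-\sin\varphi\,\mathbf a_i+\cos\varphi\,\mathbf b_i$ are orthogonal to $\mathbf p_0$, sum to zero, and have pairwise inner products $-1/q$. Let $\Pi$ be the orthogonal projection onto $\Wc$. The next identity comes from \cite{BS}.

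\begin{lemma}\label{lem:frame}
The number $t=(1/d-\sin^2\varphi)/\cos2\varphi$ lies in $[0,1/d]$, and
\[
\sum_{i=1}^d\big(t\,\mathbf a_i\mathbf a_i^T+(1-t)\,\mathbf b_i\mathbf b_i^T\big)=\Pi .
\]
\end{lemma}
\begin{proof}
The condition $|\lambda|\le\lambda_*$ is equivalent to $\sin^2\varphi\le1/d$, which gives the range of $t$. By definition, $t\cos^2\varphi+(1-t)\sin^2\varphi=1/d$. Expand $\mathbf a_i$ and $\mathbf b_i$ in the basis $\mathbf p_0,\mathbf z_i$. The mixed terms sum to zero, which leaves $\mathbf p_0\mathbf p_0^T+\frac qd\sum_i\mathbf z_i\mathbf z_i^T=\Pi$.
\end{proof}

\section{Graph perturbations and entropy inequalities}\label{sec:pert}
Fix $a>0$ with $3a\le c_0$ and $8a(d+1)<1$. Throughout this section, $\gamma\in[N^{-a},1/2]$ is deterministic, and
\[
\eta=\gamma^2,\qquad\tau=\gamma^3,\qquad\Ac=\tau\mathbb Z\cap[-2M,2M].
\]
Note that $|\Ac|\le N^{4a}$. The constants do not depend on $\gamma$.

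\subsection{Removing and rejoining edges}
For the adjacency operator, the edge removal of \cite[Section 5.1]{DPT} deletes an edge $uv$ and adds the potentials $f(v)/f(u)$ at $u$ and $f(u)/f(v)$ at $v$. The equation left at $u$ sees the deleted edge only through the pair $(f(u),f(v))$. Our construction is similar in that it keeps this pair as a label on the loose half-edge.

Precisely, for a pairing $\pi$ and a function $g:V\to\Ac$, let $\omega(\pi,g)\in(\Ac^{d+1})^V$ be the list of stars of $g$, with the neighbours ordered by half-edges. Given such a list $\omega$, the \emph{label} of $(v,i)$ is $J_i\omega_v$. Let $\Pc(\omega)$ be the set of pairings that always join a label $(x,y)$ to a label $(y,x)$. All these pairings give the same function $Ag$. Thus an exact or approximate eigenpair survives every such rejoining.

Let $P$ be the empirical law of the stars $\omega_v$, averaged over the permutations of the last $d$ coordinates. Let $P_e$ be its marginal on $(x_0,x_1)$, which is a symmetric law. Put
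\[
\Sigma(\omega)=H(P)-\tfrac d2H(P_e).
\]
The following count is the standard one behind the star--edge entropy inequality \cite{Bow,BS}.

\begin{lemma}\label{lem:count}
Let $\kappa\ge0$. For each $\omega$, let $\Bc(\omega)\subseteq\Pc(\omega)$ satisfy $|\Bc(\omega)|\le e^{-\kappa N}|\Pc(\omega)|$. Then, whp,
\begin{equation}\label{eq:count}
\sum_{g\in\Ac^V}e^{-N\Sigma(\omega(\pi,g))}\Big(1+e^{\kappa N}\mathbf 1\{\pi\in\Bc(\omega(\pi,g))\}\Big)\le e^{\gamma N}.
\end{equation}
\end{lemma}
\begin{proof}
Let $n_{xy}$ be the number of half-edges with label $(x,y)$. If $\Pc(\omega)\neq\emptyset$, Stirling's formula gives
\[
\frac{|\Pc(\omega)|}{(dN-1)!!}=\frac{\prod_{x<y}n_{xy}!\,\prod_x(n_{xx}-1)!!}{(dN-1)!!}
\le\exp\Big(-\frac{dN}2H(P_e)+C\sqrt N\Big).
\]
There are at most $(N+1)^{|\Ac|^{d+1}}\le e^{\sqrt N}$ empirical laws of stars. Each is shared by at most $e^{NH(P)}$ lists $\omega$, because averaging over permutations does not decrease entropy. Hence the left side of \eqref{eq:count} has expectation at most $e^{C\sqrt N}$. Markov's inequality concludes the proof.
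\end{proof}

\subsection{Perturbing an eigenfunction}
Fix a good pairing and an eigenfunction $f$, and let $\lambda=\lambda(f)$. Take a standard Gaussian vector $\zeta\in\R^V$ and set
\begin{equation}\label{eq:g}
w=\eta\big((A-\lambda)^2+\gamma^2\big)^{-1/2}\zeta,\qquad g=\tau\big\lfloor(f+w)/\tau\big\rfloor .
\end{equation}
Let $\mathcal E$ be the event that $\big|\|\zeta\|_2^2-N\big|\le\gamma N$ and $\|w\|_\infty\le\gamma\log N$. Each $w(v)$ has variance at most $\gamma^2$, so $\Pb(\mathcal E)\to1$ uniformly. We call a value of $g$ \emph{admissible} if it is attained on $\mathcal E$. By (H1) and (H3), an admissible $g$ takes values in $\Ac$ and satisfies
\begin{equation}\label{eq:adm}
\|g-f\|_2\le C\gamma\sqrt N,\qquad\|(A-\lambda)g\|_2\le\eta(1+C\gamma)\sqrt N .
\end{equation}
Define
\[
\Sigma_*=\tfrac12\log(2\pi e/\gamma^2)-U(\lambda).
\]
The next lemma shows that one eigenfunction produces many admissible functions. The determinant in its proof plays the role of the Jacobian in the Kac--Rice formula.

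\begin{lemma}\label{lem:many}
For every $g_0\in\Ac^V$, we have $\Pb(\mathcal E,\ g=g_0)\le e^{-N(\Sigma_*-C\gamma)}$.
\end{lemma}
\begin{proof}
The event $g=g_0$ confines $w$ to a cube of volume $\tau^N$. Let $\lambda_j$ be the eigenvalues of $A$. On $\mathcal E$, the density of $w$ is at most
\[
(2\pi\eta^2)^{-N/2}e^{-N(1-\gamma)/2}\prod_j\big((\lambda_j-\lambda)^2+\gamma^2\big)^{1/2}.
\]
The function $\frac12\log((x-\lambda)^2+\gamma^2)$ is $\gamma^{-1}$-Lipschitz. Its $\mu$-integral is at most $U(\lambda)+C\gamma$, since $\mu$ has bounded density. By (H2), the product is therefore at most $e^{N(U(\lambda)+C\gamma)}$.
\end{proof}

We now prove a matching upper bound on $\Sigma$. Fix an admissible $g$ and let $\omega=\omega(\pi,g)$. Let $S$ be the sum of a vector with law $P$ and an independent uniform vector in $[0,\tau)^{d+1}$. With $\eta'=\eta/|\mathbf n|$, define
\[
Y=(K+\eta'^2)^{-1/2}S,\qquad B_i=(K_e+\eta'^2)^{-1/2}J_i(K+\eta'^2)^{1/2}.
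\]
The matrix $B_i$ has orthonormal rows, and $B_i=\bar B_i+O(\eta)$. The vectors $B_iY$ have a common law, which is invariant under exchanging the two coordinates. For $\varepsilon\in[0,1]$ and an independent standard Gaussian vector $Z$, put
\[
Y^\varepsilon=\varepsilon Y+\sqrt{1-\varepsilon^2}\,Z,\qquad
\Delta(\varepsilon)=D(Y^\varepsilon)-\tfrac d2D(B_1Y^\varepsilon).
\]
The following is a quantitative form of the heat flow argument of \cite{BS}.

\begin{lemma}\label{lem:flow}
For every $\varepsilon\in[0,1]$, we have $\Delta(\varepsilon)\le\Sigma_*-\Sigma(\omega)+C\gamma$. In particular, taking $\varepsilon=0$, we have $\Sigma(\omega)\le\Sigma_*+C\gamma$.
\end{lemma}
\begin{proof}
The star of $\tilde f$ has mean zero. Its second moments are determined by the normalization and the eigenvalue equation, and they equal $K+O(N^{-c_0})$. By \eqref{eq:adm}, this star can be coupled with $S$ at $L^2$-distance $O(\gamma)$. The component of $Y$ along $\mathbf n/|\mathbf n|$ is $\langle\mathbf n,S\rangle/\eta$, which is also controlled by \eqref{eq:adm}. Hence
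\begin{equation}\label{eq:mom}
\begin{gathered}
\E\,\Pi Y=O(\gamma),\qquad \E\,(\Pi Y)(\Pi Y)^T=\Pi+O(\gamma),\\
\E|Y|^2\le d+1+C\gamma,\qquad\E|B_1Y|^2=2+O(\gamma).
\end{gathered}
\end{equation}
Next, $\det(K+\eta'^2)=\eta^2\det K'\,(1+O(\eta^2))$. Also,
\[
\Ent(S)=H(P)+(d+1)\log\tau,\qquad\Ent(J_1S)=H(P_e)+2\log\tau .
\]
Insert these relations into
\[
D(Y)=\tfrac12\log\det\big(2\pi(K+\eta'^2)\big)+\tfrac12\E|Y|^2-\Ent(S)
\]
and into its analogue for $B_1Y$. With Lemma \ref{lem:det}, this gives
\begin{equation}\label{eq:one}
\Delta(1)\le\Sigma_*-\Sigma(\omega)+C\gamma,\qquad D(Y)\le C\log(1/\gamma).
\end{equation}

For $0<\varepsilon<1$, let $\rho$ be the gradient of the logarithm of the density of $Y^\varepsilon$ with respect to the standard Gaussian, evaluated at $Y^\varepsilon$. The corresponding vector for $B_iY^\varepsilon$ is $\rho_i=\E[B_i\rho\mid B_iY^\varepsilon]$. By symmetry, the two coordinates of $\rho_i$ have the same second moment. Let $Q=\operatorname{diag}(t,1-t)$. Lemma \ref{lem:frame} and Jensen's inequality give
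\[
(1+C\eta)\,\E|\rho|^2\ge\sum_i\E\langle B_i\rho,QB_i\rho\rangle\ge\sum_i\E\langle\rho_i,Q\rho_i\rangle=\frac d2\,\E|\rho_1|^2 .
\]
De Bruijn's identity states that $\varepsilon\,\partial_\varepsilon D(Y^\varepsilon)=\E|\rho|^2$, and likewise for $B_1Y^\varepsilon$. So $\Delta(\varepsilon)+C\eta D(Y^\varepsilon)$ is nondecreasing in $\varepsilon$. Thus $\Delta(\varepsilon)\le\Delta(1)+C\eta D(Y)$, and \eqref{eq:one} concludes the proof.
\end{proof}

The three lemmas combine into the main tool of the paper.

\begin{proposition}\label{prop:transfer}
There is a constant $C_1$ with the following property. Let $\kappa$ and $\Bc$ be as in Lemma \ref{lem:count}, and let $\pi$ be a good pairing that satisfies \eqref{eq:count}. Then for every eigenfunction, with probability $1-o(1)$ over $\zeta$:
\begin{enumerate}
\item $g$ is admissible and $\Sigma(\omega(\pi,g))\ge\Sigma_*-C_1\gamma$;
\item if $\kappa\ge C_1\gamma$, then $\pi\notin\Bc(\omega(\pi,g))$.
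\end{enumerate}
The term $o(1)$ is uniform in $\pi$ and $f$.
\end{proposition}
\begin{proof}
By \eqref{eq:count}, at most $e^{N(\Sigma_*-C_1\gamma+\gamma)}$ admissible functions violate (1). By \eqref{eq:count} and Lemma \ref{lem:flow}, at most $e^{N(\Sigma_*+C\gamma-\kappa)}$ admissible functions have $\pi\in\Bc(\omega(\pi,g))$. Multiply these numbers by the bound of Lemma \ref{lem:many} and take $C_1$ large.
\end{proof}

\subsection{Removing a random set of edges}
Let $R$ contain each edge independently with probability $s\in(0,1)$, and remove the edges of $R$. Let $\Dc$ be the information that remains: the list $\omega$, the set of loose half-edges, and the pairing of the other half-edges.

A \emph{marking} is a pair $(\chi,\chi')$ of functions from the loose half-edges to $[0,1]$. Let $r_{xy}$ be the number of loose half-edges with label $(x,y)$, and let $\chi_{xy},\chi'_{xy}$ be the sums of $\chi,\chi'$ over them. The next lemma says that, given the label, the marks on the two ends of a removed edge are nearly uncorrelated.

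\begin{lemma}\label{lem:dec}
For every $\varepsilon>0$ there are $\delta,\gamma_0>0$ with the following property. Fix $\gamma<\gamma_0$ and $s\in(0,1)$. Assign to each $\Dc$ a family $\Fc(\Dc)$ of at most $e^{\delta N}$ markings. Then, whp, for every eigenfunction and with probability $1-o(1)$ over $\zeta$ and $R$, all markings in $\Fc(\Dc)$ satisfy
\begin{equation}\label{eq:dec}
\bigg|\sum_{h\text{ loose}}\chi(h)\chi'(\pi(h))-\sum_{r_{xy}>0}\frac{\chi_{xy}\,\chi'_{yx}}{r_{xy}}\bigg|\le\varepsilon N .
\end{equation}
Here $\Dc$ is formed from $\omega(\pi,g)$, with $g$ as in \eqref{eq:g}.
\end{lemma}
\begin{proof}
First fix $\omega$ and take $\pi$ uniform in $\Pc(\omega)$. Given $\Dc$, the loose half-edges are rejoined uniformly, subject to their labels. For a fixed marking, the conditional mean of the first sum in \eqref{eq:dec} equals the second sum up to $O(|\Ac|)$. The error comes from the labels $(x,x)$.

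Exchanging the partners of two half-edges with the same label changes the first sum by at most $4$. Expose the pairs one at a time. Azuma's inequality shows that \eqref{eq:dec} fails with probability at most $2e^{-c\varepsilon^2N}$. With $\delta=c\varepsilon^2/4$, it fails for some marking in $\Fc(\Dc)$ with probability at most $e^{-2\delta N}$.

Let $\Bc(\omega)$ consist of the pairings for which this failure has probability more than $e^{-\delta N}$ over $R$. Then $|\Bc(\omega)|\le e^{-\delta N}|\Pc(\omega)|$. Apply Lemma \ref{lem:count} and Proposition \ref{prop:transfer} with $\kappa=\delta$ and $\gamma_0=\min(1/2,\delta/C_1)$.
\end{proof}

\section{Local limit of the eigenfunctions (proof of Theorem \ref{thm:wave})}\label{sec:local}

\subsection{Moments on a star}

\begin{proposition}\label{prop:star}
For every $L\ge3$ there is $c_L>0$ such that the following holds whp. For every eigenfunction $f$, the mixed moments of order at most $L$ of a star of $\tilde f$ are within $N^{-c_L}$ of those of a star of $\Psi_{\lambda(f)}$.
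\end{proposition}
\begin{proof}
In this proof the constants may depend on $L$. Take $\gamma=N^{-a}$ and $\Bc=\emptyset$. By Proposition \ref{prop:transfer} and Lemma \ref{lem:flow}, whp every eigenfunction has an admissible $g$ with
\begin{equation}\label{eq:small}
\Delta(\varepsilon)\le C\gamma\qquad\text{for all }\varepsilon\in[0,1].
\end{equation}
We use this with $\varepsilon=\gamma^{1/(2L+2)}$. Note that $\varepsilon M\to0$.

Both $\Pi Y$ and $B_1Y$ are bounded by $CM$. Define symmetric tensors $T_k$ of order $k$ on $\Wc$ by
\[
\E\exp\big(\langle y,\Pi Y\rangle-|y|^2/2\big)=\sum_{k\ge0}\langle T_k,y^{\otimes k}\rangle/k!,\qquad y\in\Wc .
\]
Thus $T_k$ is the mean of the $k$-th Hermite tensor of $\Pi Y$. It is invariant under permutations of the $d$ neighbours. Mehler's formula on the diagonal, with parameter $M^{-2}$, gives $\|T_k\|^2/k!\le CM^{2k}$ uniformly in $k$.

The density of $\Pi Y^\varepsilon$ with respect to the standard Gaussian on $\Wc$ is $1+u$, where $u=\sum_{k\ge1}u_k$. Here $u_k$ lies in the $k$-th Gaussian chaos and $\|u_k\|_2^2=\varepsilon^{2k}\|T_k\|^2/k!$. Hypercontractivity gives $\|u_k\|_3\le2^{k/2}\|u_k\|_2$. Put
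\[
b^2=\sum_{k=1}^L\varepsilon^{2k}\|T_k\|^2/k!,
\]
so that $b\le C\varepsilon M$. Since $|(1+u)\log(1+u)-u-u^2/2|\le C|u|^3$ for $u\ge-1$, we obtain
\begin{equation}\label{eq:exp}
D(\Pi Y^\varepsilon)=\tfrac12b^2+O\big(b^3+(\varepsilon M)^{2L+2}\big).
\end{equation}
The same expansion holds for $B_1Y^\varepsilon$, with the Hermite tensors $T'_k$ of $B_1Y$ in place of $T_k$.

The tensor $T_k'$ is invariant under exchanging the two coordinates of $\R^2$. By \eqref{eq:mom}, the difference $B_1Y-\bar B_1\Pi Y$ is $O(\eta)$ in $L^2$. Hence, for $k\le L$, the tensor $T'_k$ differs by $O(\eta M^k)$ from the restriction of $T_k$ to $E_1$, written in the basis $\mathbf a_1,\mathbf b_1$. Lemma \ref{lem:tensor} therefore gives
\[
\|T_k\|^2-\tfrac d2\|T_k'\|^2\ge c\|T_k\|^2-C\eta M^{2k},\qquad3\le k\le L .
\]
For $k=1,2$ we have $T_k=O(\gamma)$ by \eqref{eq:mom}. Since $D(Y^\varepsilon)\ge D(\Pi Y^\varepsilon)$, we deduce from \eqref{eq:small} and \eqref{eq:exp} that
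\[
cb^2\le C\big(\gamma+b^3+(\varepsilon M)^{2L+2}\big).
\]
As $b\to0$, the cubic term can be absorbed. Thus $\|T_k\|^2\le C\varepsilon^2M^{2L+2}$ for $1\le k\le L$, and the right side is at most a negative power of $N$.

So the moments of $\Pi Y$ up to order $L$ are standard Gaussian up to a polynomially small error. The star of $\tilde f$ is at $L^2$-distance $O(\gamma)$ from $K^{1/2}\Pi Y$, and both are bounded by $CM$. This proves the claim.
\end{proof}

\subsection{Passing to the tree}\label{sec:tree}
We will apply Lemma \ref{lem:dec} with rational $\varepsilon,\gamma,s$ and with countably many assignments $\Fc$. These are specified in the proofs of Theorem \ref{thm:wave} and Lemma \ref{lem:colour}. By a diagonal argument, there are sets $\Omega_N$ of good pairings, whose probability given simplicity tends to one, with the following property. Each of these conclusions, and Proposition \ref{prop:star} for each $L$, holds throughout $\Omega_N$ for all large $N$.

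A \emph{good sequence} is a sequence of eigenfunctions $f_N$ of pairings in $\Omega_N$, along some $N\to\infty$, such that $\lambda(f_N)$ converges to some $\lambda\in I$. Take a good sequence and arbitrary functions $\xi_N:V\to\{0,1\}$. Along a subsequence, $(f_N,\xi_N)$ converges locally to an invariant process $(X,\xi)$ on $\Tc$. By Proposition \ref{prop:star}, the stars of $X$ have the same law as those of $\Psi_\lambda$.

Fix $\gamma$ and $s$. Then $(f_N,\xi_N,w_N,R_N)$ converges locally, in probability over $\zeta$ and $R_N$, to a process $(X,\xi,w,R)$. Here $w$ is given by \eqref{eq:g} on $\Tc$, the set $R$ is Bernoulli percolation, and $(X,\xi)$, $w$, $R$ are independent. To see this, approximate the function of $A$ in \eqref{eq:g} by polynomials, uniformly on $[-d,d]$. For a polynomial, the added randomness has finite range, and the claim follows from Chebyshev's inequality and the scarcity of short cycles.

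The rounded function $g$ converges as well, since $X(o)+w(o)$ has no atoms. For an edge $e=uv$ of $\Tc$, write $X_e=(X(u),X(v))$ and $g_e=(g(u),g(v))$.

Suppose that, with probability tending to one, $\Fc(\Dc)$ contains a marking given by local functions of $(f_N,\xi_N,g_N,R_N)$ that are almost surely continuous at the limit. Let $\chi,\chi'$ be the limiting marks at the two ends of $e$, conditioned on $e\in R$. Dividing \eqref{eq:dec} by $sdN$ gives
\begin{equation}\label{eq:lim}
\Big|\E[\chi\chi']-\E\big[\E[\chi\mid g_e]\,\E[\chi'\mid g_e]\big]\Big|\le\frac{\varepsilon}{sd}.
\end{equation}
The sum over labels converges because the labels are tight and each summand is at most $r_{xy}$.

Finally, for every bounded function $G$ of $(X,\xi,R)$,
\begin{equation}\label{eq:cond}
\E[G\mid g_e]\to\E[G\mid X_e]\quad\text{in }L^2\text{ as }\gamma\to0 .
\end{equation}
Indeed, by the independence of $w$ we may replace $G$ by $\E[G\mid X_e]$. For bounded continuous functions of $X_e$, the claim follows from $g_e\to X_e$. It extends to all functions of $X_e$ by density, because conditional expectation is a contraction.

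\begin{proof}[Proof of Theorem \ref{thm:wave}]
The moment estimate is contained in Proposition \ref{prop:star}. Since $I$ is compact and the law of $\Psi_\lambda$ is continuous in $\lambda$, it remains to show that every limit $X$ as above has the law of $\Psi_\lambda$.

We claim that $X$ has the \emph{Markov property}: given $X_e$, its restrictions to the two sides of $e$ are independent. Let $F$ and $F'$ be continuous $[0,1]$-valued functions of $X_e$ and of the values up to depth $r$ on the first and the second side, respectively. It suffices to prove
\begin{equation}\label{eq:markov}
\E[FF']=\E\big[\E[F\mid X_e]\,\E[F'\mid X_e]\big].
\end{equation}
By the invariance of $X$, we may assume that $F$ and $F'$ are invariant under the automorphisms that fix both ends of $e$. By density, countably many such pairs suffice.

Take $s=1/2$, and let $\Fc(\Dc)$ consist of the following single marking. If the part of $\Gc\setminus R$ behind a loose half-edge $h$ is a complete $q$-ary tree up to depth $r$, let $\chi(h)$ and $\chi'(h)$ be the values of $F$ and $F'$ on $g$ and the label of $h$. Otherwise let both be zero. In \eqref{eq:lim}, the condition that no further edge is removed multiplies both terms by the same positive constant, which depends only on $d$ and $r$. Let $\gamma\to0$, using \eqref{eq:cond} and the continuity of $F,F'$. Then let $\varepsilon\to0$. This gives \eqref{eq:markov}.

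By the Markov property, $X$ is generated star by star from Gaussian conditional laws. So it is a centred invariant Gaussian process of variance one that solves the eigenvalue equation. Its covariance satisfies \eqref{eq:radial}, and therefore $X$ has the law of $\Psi_\lambda$.
\end{proof}

By (H2), every $\lambda\in I$ is the limit of a good sequence. Hence the proof also recovers the Markov property of every $\Psi_\lambda$, which goes back to \cite{El2}.

\section{Nodal domains and level sets (proofs of Theorems \ref{thm:count} and \ref{thm:giant})}\label{sec:nodal}

\subsection{The nodal count}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We have $\nu(f)=\sum_{f(v)\ne0}|\mathcal N_v|^{-1}$, where $\mathcal N_v$ is the nodal domain of $v$. Up to an error $1/r$, each summand is determined by the signs in the ball of radius $r$ around $v$. The same holds for $\Psi_\lambda$, whose values have no atoms. Thus $\nu_d$ is a uniform limit of continuous functions, and the convergence follows from Theorem \ref{thm:wave}.

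For positivity we use the ratios $G_r=\phi_{r-1}/\phi_r$, which are the radial analogue of the generating functions of \cite[Section 6.1]{DPT}. Suppose that all $\phi_r$ are positive. Then
\[
\lambda=G_r+q/G_{r+1}\ge\lambda_*\sqrt{G_r/G_{r+1}},\qquad0<G_r<\lambda .
\]
Multiplying over $1\le r\le n$ gives $\lambda^n\ge\lambda_*^n\sqrt{G_1/\lambda}$ for all $n$, and so $\lambda\ge\lambda_*$.

Hence, for $\lambda<\lambda_*$, there is a first $r$ with $\phi_r\le0$. If $\phi_r=0$, then $\phi_{r+1}<0$ by \eqref{eq:radial}. So the radial solution is positive at $o$ and strictly negative on some sphere. It equals $\E[\Psi_\lambda\mid\Psi_\lambda(o)=1]$, so its restriction to any ball lies in the support of the wave. Thus $\mathcal N_o$ is finite with positive probability.

Conversely, suppose that a solution $\psi$ has a finite positive nodal domain. The adjacency matrix $A'$ of the domain satisfies $A'\psi\ge\lambda\psi$ there, so its spectral radius is at least $\lambda$. Finite subtrees of $\Tc$ have spectral radius strictly below $\lambda_*$. Hence $\nu_d(\lambda_*)=0$.
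\end{proof}

\subsection{Infinite clusters of the wave}
Fix $\lambda$ and $\alpha$ with $\theta_d(\lambda,\alpha)>0$, and let $X=\Psi_\lambda$. Call a node $v$ \emph{open} if $X(v)>\alpha$. For a directed edge $uv$, let $C_{uv}$ be the cluster of $v$ after this edge is removed; it is empty if $v$ is not open. Call a tree \emph{thick} if, for some $s>0$, deleting its edges independently with probability $s$ leaves an infinite component with positive probability.

We need two facts about invariant percolation on $\Tc$.
\begin{enumerate}
\item[(T1)] Almost surely, every cluster with at least three ends is thick. Indeed, it has branching number greater than one \cite{Hag}, and the percolation threshold of a tree is the inverse of its branching number \cite{LP}.
\item[(T2)] If each node sends at most unit mass to other nodes by an invariant rule, then almost surely no node receives infinite mass. This follows from the mass transport principle \cite{Hag,LP}.
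\end{enumerate}

We also use the following observation. Along a path $u,v,u',v'$, the pair $(X(u'),X(v'))$ has a positive conditional density on $\R^2$ given $(X(u),X(v))$. This follows from the Markov property and Section \ref{sec:star}. If $v$ and $u'$ are open, then $C_{u'v'}\subseteq C_{uv}$. Therefore:
\begin{enumerate}
\item[(T3)] Consider one of the properties ``infinite'', ``has at least two ends'' and ``thick''. Suppose that, with positive probability, $u$ is open and $C_{uv}$ has this property. Then $C_{uv}$ has it with positive probability given $(X(u),X(v))=(x,y)$, for all $x\in\R$ and $y>\alpha$.
\end{enumerate}

\begin{lemma}\label{lem:thick}
Almost surely, every infinite cluster is thick.
\end{lemma}
\begin{proof}
An infinite cluster contains a ray, so (T3) applies to the property ``infinite''. By the Markov property, given any star, there is a positive probability that the branches at all its open neighbours are infinite.

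With positive probability, an open node has exactly one open neighbour: take $x_2,\dots,x_d$ very negative. Suppose that no open node could have three open neighbours. Then, with positive probability, some cluster would be a ray. Sending all its mass to its endpoint contradicts (T2). Hence three open neighbours occur, and (T3) applies to the property ``has at least two ends''.

Suppose that clusters with one or two ends occur. Then, with positive probability, $v$ is open and $C_{vu}$ has exactly one end. By the Markov property and (T3), with positive probability $C_{uv}$ has in addition at least two ends. The cluster then contains nodes with three infinite branches, and none of them lies in $C_{vu}$. Let each node divide unit mass equally among the nearest such nodes of its cluster. The infinitely many nodes of $C_{vu}$ all send their mass to the same finite set, which contradicts (T2). The claim now follows from (T1).
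\end{proof}

\subsection{Uniqueness of the giant cluster}
The next lemma shows that the large clusters of an eigenfunction cannot be separated into two substantial groups. The union bound over colourings of large components is the one used in sprinkling arguments, as in \cite{ABS}. Here the rejoining of edges replaces sprinkling.

\begin{lemma}\label{lem:colour}
Let $f_N$ be a good sequence with $\lambda(f_N)\to\lambda$. Let $\alpha_N\to\alpha$, and assume $\theta_d(\lambda,\alpha)>0$. Let $\xi_N:V\to\{0,1\}$ be constant on each cluster of $f_N$ at level $\alpha_N$, and suppose that $(f_N,\xi_N)$ converges locally to $(X,\xi)$. Then there is a deterministic $j\in\{0,1\}$ such that, almost surely, $\xi=j$ on all infinite clusters of $X$ at level $\alpha$.
\end{lemma}
\begin{proof}
Since $X(o)$ has no atoms, the sets $\{f_N>\alpha_N\}$ converge jointly to $\{X>\alpha\}$. In particular, $\xi$ is constant on the clusters of $X$.

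For an integer $\ell$, we define $\Fc(\Dc)$ as follows. Choose a set $O\subseteq V$ that differs from some superlevel set of $g$ in at most $N/\ell$ nodes. Consider the components with at least $\ell$ nodes that $O$ induces in $\Gc\setminus R$, and colour each of them $0$ or $1$. Let $\chi(h)$ indicate that the node of $h$ has colour $1$, and let $\chi'(h)$ indicate that it has colour $0$. The number of these markings is at most
\[
(|\Ac|+1)\,2^{N/\ell}\sum_{i\le N/\ell}\binom Ni .
\]
Given $\varepsilon$, this is below $e^{\delta N}$ once $\ell$ is large enough.

By \eqref{eq:adm} and Theorem \ref{thm:wave}, the sets $\{f_N>\alpha_N\}$ and $\{g_N>\alpha_N\}$ differ in at most $(C\sqrt\gamma+o(1))N$ nodes. So, for small $\gamma$, the family contains the marking given by $O=\{f_N>\alpha_N\}$ and the colouring $\xi_N$. For this marking $\chi\chi'=0$ in \eqref{eq:lim}, because adjacent open nodes have the same colour. Letting $\gamma\to0$ and using \eqref{eq:cond}, we get
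\[
\E\big[\E[\chi\mid X_e]\,\E[\chi'\mid X_e]\big]\le\frac\varepsilon{sd}.
\]
Requiring the components to be infinite only decreases $\chi$ and $\chi'$, and it removes their dependence on $\ell$. For these smaller marks the left side is therefore zero, for every rational $s$.

For $i=0,1$, put
\[
p_i(x,y)=\Pb\big(C_{uv}\text{ is thick and }\xi(v)=i\ \big|\ X(u)=x,\ X(v)=y\big).
\]
If $C_{uv}$ is thick, then for all small $s$ the node $v$ lies in an infinite component of $C_{uv}\setminus R$ with positive probability. It follows that
\[
p_1(x,y)\,p_0(y,x)=0\qquad\text{for almost all }(x,y).
\]
By Lemma \ref{lem:thick} and (T3), we have $p_0+p_1>0$ almost everywhere on $(\alpha,\infty)^2$. On this set we thus have, almost everywhere,
\[
p_1(x,y)>0\ \Rightarrow\ p_0(y,x)=0\ \Rightarrow\ p_1(y,x)>0\ \Rightarrow\ p_0(x,y)=0 .
\]
Hence $j(x,y)=\mathbf 1\{p_1(x,y)>0\}$ is symmetric there. Moreover, $\xi(v)=j(X(u),X(v))$ almost surely whenever $u$ is open and $C_{uv}$ is thick.

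Let $v_1,v_2$ be two neighbours of $u$. Condition on the values $x,y_1,y_2>\alpha$ at $u,v_1,v_2$. By the Markov property and (T3), both $C_{uv_1}$ and $C_{uv_2}$ are thick with positive probability. The nodes $v_1$ and $v_2$ lie in the same cluster, so $j(x,y_1)=j(x,y_2)$ for almost all such triples. Thus $j$ depends only on its first variable. Being symmetric, it is constant.

By Lemma \ref{lem:thick}, every infinite cluster contains an edge $uv$ for which $C_{uv}$ is thick. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:giant}]
Take a good sequence with $\lambda(f_N)\to\lambda$. Let $\alpha_N\to\alpha$, and write $\theta=\theta_d(\lambda,\alpha)$. We first show that
\begin{equation}\label{eq:seq}
L_1(f_N,\alpha_N)/N\to\theta,\qquad L_2(f_N,\alpha_N)/N\to0 .
\end{equation}
By Theorem \ref{thm:wave}, we can let $\ell_N\to\infty$ so slowly that $\ell_N=o(N)$ and the clusters with at least $\ell_N$ nodes cover $(\theta+o(1))N$ nodes. It therefore suffices to exclude a subsequence along which $L_1/N\to\theta'<\theta$.

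Along such a subsequence, some union of these clusters has limiting density $\theta''\in(0,\theta)$. If $\theta'>0$, take the largest cluster. If $\theta'=0$, add clusters until the density first exceeds $\theta/2$. Let $\xi_N$ be the indicator of the union, and pass to a local limit $(X,\xi)$. Then $\Pb(\xi(o)=1)=\theta''$, and $\xi$ vanishes outside the infinite clusters. By Lemma \ref{lem:colour}, this probability is $0$ or $\theta$. This contradiction proves \eqref{eq:seq}.

Next let $(\lambda^k,\alpha^k)\to(\lambda,\alpha)$ in $I\times\R$. By (H2) and \eqref{eq:seq}, we can choose increasing $N_k$ and eigenfunctions $f^k$ of pairings in $\Omega_{N_k}$ such that
\[
|\lambda(f^k)-\lambda^k|\le1/k,\qquad
\big|L_1(f^k,\alpha^k)/N_k-\theta_d(\lambda^k,\alpha^k)\big|\le1/k .
\]
They form a good sequence, so \eqref{eq:seq} gives $\theta_d(\lambda^k,\alpha^k)\to\theta_d(\lambda,\alpha)$. Thus $\theta_d$ is continuous. Continuity, \eqref{eq:seq} and the compactness of $I\times[-\alpha_0,\alpha_0]$ show that the supremum in the theorem tends to zero uniformly on $\Omega_N$.
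\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Suppose that $\theta_d(\lambda,0)=0$. Then all nodal domains of $\Psi_\lambda$ are finite trees, and each has one more node than it has edges. Averaging over each domain by mass transport gives, for adjacent $u$ and $v$,
\[
0<\nu_d(\lambda)=1-\frac d2\,\Pb\big(\Psi_\lambda(u)\Psi_\lambda(v)>0\big)
=1-\frac d2\Big(1-\frac{\arccos(\lambda/d)}\pi\Big).
\]
This forces $\lambda<-d\cos(2\pi/d)$. By continuity, $\theta_d(\cdot,0)$ is bounded away from zero on the remaining compact part of $I$. Now apply Theorem \ref{thm:giant} to $f$ and to $-f$.

For $d\ge8$ we have $d\cos(2\pi/d)\ge d/\sqrt2>\lambda_*$, so all of $I$ is covered. Finally, the second largest eigenvalue tends to $\lambda_*$ by (H1) and (H2). The equality $\nu_d(\lambda_*)=0$ means that $\theta_d(\lambda_*,0)=1/2$, which gives the last claim.
\end{proof}

\appendix

\section{A technical lemma}
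We use the notation of Section \ref{sec:star}. For a symmetric tensor $T$ on $\Wc$, let $T_e$ be its restriction to $E_1$. Let $\iota$ be the reflection of $E_1$ that exchanges $\mathbf a_1$ and $\mathbf b_1$. It also exchanges $\mathbf p_0$ and $\mathbf p_1$. Tensor norms are Hilbert--Schmidt norms.

\begin{lemma}\label{lem:tensor}
For each $k\ge3$ there are $c,C>0$, depending only on $d$ and $k$, with the following property. For all $\lambda\in I$, every symmetric tensor $T$ of order $k$ on $\Wc$ that is invariant under permutations of the $d$ neighbours satisfies
\[
\|T\|^2-\tfrac d2\|T_e\|^2+C\|T_e-\iota T_e\|^2\ge c\|T\|^2 .
\]
\end{lemma}
\begin{proof}
If the claim fails, compactness gives $\lambda\in I$ and an invariant $T\ne0$ with $T_e=\iota T_e$ and $\|T\|^2\le\frac d2\|T_e\|^2$. Write $T[\mathbf y]$ for the contraction of $T$ with a vector $\mathbf y$. By Lemma \ref{lem:frame},
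\begin{align*}
\|T\|^2&=\sum_i\Big(t\|T[\mathbf a_i]\|^2+(1-t)\|T[\mathbf b_i]\|^2\Big)\\
&\ge\sum_i\Big(t\big\|T[\mathbf a_i]|_{E_i}\big\|^2+(1-t)\big\|T[\mathbf b_i]|_{E_i}\big\|^2\Big)=\frac d2\|T_e\|^2 .
\end{align*}
The last equality holds because the two restricted squared norms are equal and sum to $\|T_e\|^2$. So equality holds throughout. This means that $T[\mathbf b_i]\in E_i^{\otimes(k-1)}$ for all $i$, and that the same holds for $T[\mathbf a_i]$ if $t>0$.

Suppose that $t>0$. Then $T[\mathbf p_0]$ is a tensor on $E_1\cap E_2=\R\mathbf p_0$. Hence $T=c_1\mathbf p_0^{\otimes k}+T'$, where $T'$ is a tensor on $\Wc\cap\mathbf p_0^\perp$. Moreover $T'[\mathbf z_i]=c_2\mathbf z_i^{\otimes(k-1)}$, with $c_2$ independent of $i$. Sum over $i$ and pair with $\mathbf z_1^{\otimes(k-1)}$. This gives
\[
c_2\big(1+q(-1/q)^{k-1}\big)=0 .
\]
Since $k\ge3$ and $q\ge2$, we get $c_2=0$, and so $T'=0$. Now $T_e=\iota T_e$ forces $c_1=0$, a contradiction.

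Suppose that $t=0$. Then $\varphi\ne0$, and Lemma \ref{lem:frame} shows that $\mathbf b_1,\dots,\mathbf b_d$ is an orthonormal basis of $\Wc$. The vector $\mathbf p_0$ is proportional to their sum. View $T$ as a homogeneous polynomial in the corresponding coordinates $y_i$, and put $\bar y=\sum_iy_i$.

Each $\partial_iT$ is a polynomial in $(y_i,\bar y)$. For $i\ne j$, the derivative $\partial_i\partial_jT$ is therefore a polynomial both in $(y_i,\bar y)$ and in $(y_j,\bar y)$. Since $d\ge3$, it is a multiple of $\bar y^{k-2}$. By invariance, the multiple is the same for all $i\ne j$. Hence
\[
T=c_1\mathbf p_0^{\otimes k}+c_2\sum_i\mathbf b_i^{\otimes k}.
\]
For $j\ne1$, the vectors $\mathbf b_j$ have a common projection $\pm q^{-1/2}\mathbf a_1$ onto $E_1$. So
\[
0=T_e-\iota T_e=c_1\big(\mathbf p_0^{\otimes k}-\mathbf p_1^{\otimes k}\big)
+c_2\big(1-(\pm1)^kq^{1-k/2}\big)\big(\mathbf b_1^{\otimes k}-\mathbf a_1^{\otimes k}\big).
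\]
The vectors $\mathbf p_0,\mathbf p_1,\mathbf a_1,\mathbf b_1$ are pairwise non-parallel, because $0<|\varphi|<\pi/4$. For $k\ge3$ their $k$-th tensor powers are linearly independent, by a Vandermonde determinant. Thus $c_1=c_2=0$, again a contradiction.
\end{proof}

\end{document}
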